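# RIGIDITY THEOREMS FOR EMBEDDED MINIMAL SURFACES WHOSE GAUSS MAP OMITS FOUR POINTS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. A complete, embedded, nonflat minimal surface in $\mathbb R^3$ whose Gauss map omits four points is a singly or doubly periodic Scherk surface. This proves the Four Point Conjecture of Meeks, Pérez and Ros. More generally, every complete embedded minimal surface that gives equality in Fujimoto's ramification inequality is periodic.

## Introduction

In [4] Fujimoto proved that the Gauss map of a complete nonflat minimal surface in $\mathbb R^3$ omits at most four points, improving results of Osserman and Xavier [16, 21]. He extended the theorem to ramified values in [5], and Ros [18] later approached the related curvature estimates by rescaling. The number four is attained by Scherk's singly and doubly periodic surfaces. Among immersed surfaces the extremal case is flexible, since any four points are omitted by an example of Voss [16].

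For embedded surfaces, the Four Point Conjecture of Meeks, Pérez and Ros asserts that Scherk's surfaces are the only extremal examples; see the problem lists in [7, 8]. Mo and Osserman [14] showed that when four values are omitted, every other value is taken infinitely often. The characterizations of Scherk's surfaces in [6, 10, 13, 17] all assume that the surface has an infinite symmetry group.

In this paper we show that periodicity follows from the hypothesis on the Gauss map. The most important case of our result is the following.

**Theorem 0.1.** *Let $M\subset\mathbb R^3$ be a complete, connected, oriented, embedded minimal surface which is not a plane. If its Gauss map omits four points, then $M$ is a singly or doubly periodic Scherk surface.*

Here "embedded" means injectively immersed. Nothing is assumed about properness, curvature, area growth or topology. The full statement, Theorem 5.14, covers every case of equality in Fujimoto's ramification inequality. It shows, for instance, that eight totally ramified values force a complete embedded nonflat minimal surface to be triply periodic. We do not address the companion questions about surfaces whose Gauss map omits only two or three points.

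The proof rests on the compactness argument without area bounds that Tinaglia used in [20] for disks with small mean curvature. A limit of embedded surfaces with bounded curvature is proper, and the convergence has multiplicity one. We apply this near the maxima of a holomorphic function $F$, a borderline version of the auxiliary functions in [4, 5], and find that the limits are periodic. Multiplicity one carries their closed curves back to the original surface. The period conditions along these curves then prevent $F$ from varying.

## 1. Minimal Surfaces

1. **Definitions.** Let $X\colon M\to\mathbb R^3$ be an oriented minimal surface with unit normal $N$ and second fundamental form $A$. Balls $B_r(x)$ and distances are intrinsic. Let $G$ be the stereographic projection of $N$, and let $X^*$ be the locally defined conjugate immersion. The Weierstrass representation [16] reads
$$\Phi=dX+i\,dX^*=\big(1-G^2,\;i(1+G^2),\;2G\big)\,\omega,\qquad ds=(1+|G|^2)|\omega| .$$
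Up to a universal sign, $dX^*=N\times dX$. For a closed curve $\gamma$ we have $\int_\gamma\Phi=i\,\mathrm{Flux}(\gamma)$.

We say that $G$ is *ramified over $a$ with order at least $m$* if every solution of $G=a$ has multiplicity at least $m$. Order $\infty$ means that $a$ is omitted. If $M$ is complete and nonflat, and $G$ is ramified over distinct points $a_j$ with orders at least $m_j$, then $\sum(1-1/m_j)\le4$ by [5].

We fix distinct points $a_1,\dots,a_q$ and orders $m_j\in\{2,3,\dots,\infty\}$ with
$$\sum_{j=1}^q\Big(1-\frac1{m_j}\Big)=4. \tag{1.1}$$
After a rotation, no $a_j$ is $\infty$. Let $\mathcal M$ be the class of complete, connected, oriented, embedded, nonflat minimal surfaces whose Gauss map is ramified over each $a_j$ with order at least $m_j$. All constants may depend on these data.

2. **The function $F$.** Let $m$ be the least common multiple of the finite $m_j$, with $m=1$ if there are none. The polynomial
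$$P(z)=\prod_j(z-a_j)^{m(1-1/m_j)}$$
has degree $4m$. Let $V$ be the compact connected Riemann surface of $y^m=P(z)$, punctured at the points over those $a_j$ with $m_j=\infty$. The form
$$\Phi_0=\big(1-z^2,\;i(1+z^2),\;2z\big)\frac{dz}{y}$$
is holomorphic and nowhere zero on $V$, and it has simple poles at the punctures. It therefore defines a complete metric on $V$ with bounded Gaussian curvature $K_0$.

For $M\in\mathcal M$ put
$$F=\frac{(dG/\omega)^m}{P(G)},\qquad h=|F|^{1/m}.$$
Where $G$ takes the value $a_j$ with multiplicity $k$, the order of $F$ is $m(k/m_j-1)\ge0$. At a pole of $G$ of order $k$ it is $m(k-1)\geq 0$. Thus $F$ is holomorphic and not identically zero. Dilating $M$ by $\lambda$ divides $h$ by $\lambda$.

Suppose that $F$ has a nonvanishing holomorphic $m$-th root $\varphi$ on some open set. There, setting $y=dG/(\varphi\omega)$ lifts $G$ to a local biholomorphism $\widetilde G$ into $V$, and
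$$\widetilde G^*\Phi_0=\varphi\,\Phi. \tag{1.2}$$
So $h^2ds^2$ is the pullback of the metric of $V$, and the Gaussian curvature of $M$ is $h^2K_0$. By continuity, $|A|\le Ch$ on all of $M$.

3. **Core and wings.** Suppose that $m_j=\infty$. Rotate coordinates so that $a_j$ becomes $0$, and let $(G_j,\omega_j)$ be the resulting Weierstrass data of $M$. The same rotation, applied to a branch of $\Phi_0$, gives a form with a simple pole at $a_j$. In a suitable coordinate $\zeta$ centered at $a_j$, this form is $b_j\,d\zeta/\zeta$ with $b_j\neq0$. We scale these coordinates so that the disks $\{|\zeta|\le1\}$ are disjoint, contain no other $a_i$, and correspond to $|G_j|\le1$.

A *wing* of $M$ is a component of $G^{-1}(\{|\zeta|<1\})$. The *core* $\mathcal C$ is the complement of all the wings. If every $m_j$ is finite, then $\mathcal C=M$. On the closure of a wing we define locally
$$\xi=-|b_j|\log\zeta(G),\qquad w=\operatorname{Re}\xi .$$
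Then
$$|\omega_j|\le ds\le2|\omega_j|,\qquad |d\xi|=h|\omega_j|,\qquad h\,ds=(1+|G_j|^2)|d\xi|. \tag{1.3}$$
Both $G_j$ and $dG_j/d\xi$ are $O(e^{-\beta w})$ for some $\beta>0$. We set $w=0$ on the core. Then $w$ is continuous on $M$, positive and harmonic on the wings, and $|\nabla w|\le h$.

A *flat disk* is a locally isometric map from a Euclidean disk into a wing endowed with the flat metric $|\omega_j|$. Flat disks allow us to control the wings from the core.

**Lemma 1.2.** *Let $M\in\mathcal M$ and $y\in M$ with $h(y)\ne0$. There exists $z\in\mathcal C$ such that*
$$h(z)\ge\tfrac14h(y),\qquad \operatorname{dist}(y,z)\le\min\Big(2\operatorname{dist}(y,\mathcal C),\;\frac{4w(y)}{h(y)}\Big).$$

*Proof.* We may assume that $y$ lies in a wing. Let $t$ be the radius of the largest flat disk centered at $y$. It is finite, because $w$ is positive, harmonic and nonconstant. By completeness, some boundary point of the disk maps to a point $z\in\mathcal C$. By (1.3), $t\le\operatorname{dist}(y,\mathcal C)$ and $\operatorname{dist}(y,z)\le2t$.

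On the disk, the Euclidean gradient of $w$ has norm $h$. The gradient estimate for positive harmonic functions gives $h(y)\le2w(y)/t$. Harnack's inequality gives $w\ge w(y)\frac{t-r}{t+r}$ at distance $r$ from the center. Since $w(z)=0$, it follows that $h(z)\ge w(y)/(2t)$. □

## 2. Compactness Theorems

In this section we take limits of surfaces in $\mathcal M$ and describe the surfaces on which $F$ is constant. The first theorem is the form of the argument in [20, Theorem 2.8] that we need. Its multiplicity statement follows from a stability argument of Meeks and Rosenberg [11].

**Theorem 2.3.** *Let $M_n$ be embedded oriented minimal surfaces through the origin. Suppose that the balls $\overline B_{R_n}(0)$ are compact and disjoint from $\partial M_n$, that $R_n\to\infty$, and that $|A|\le C$ on them. Then a subsequence of the pointed surfaces converges smoothly to a complete connected minimal immersion $X\colon S\to\mathbb R^3$.*

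*If $S$ is not flat, then $X$ is a proper embedding. In that case every compact domain of $S$ is a limit of normal graphs over it which are contained in $M_n$.*

*Proof.* The existence of the pointed limit is standard. Suppose that $S$ is not flat and that $X(p)=X(p')$ with $p\ne p'$. The sheets through $p$ and $p'$ are limits of disjoint disks, so they cannot cross. By the maximum principle they coincide near $X(p)$.

Analytic continuation gives two coverings $\pi,\pi'\colon\widetilde S\to S$ by the universal cover. They satisfy $X\pi=X\pi'$ and send a base point to $p$ and $p'$ respectively. Over any compact connected domain of $\widetilde S$ containing the base point, $M_n$ therefore provides two minimal normal graphs. They differ at the base point, and hence everywhere, since $M_n$ is embedded.

The normalized difference of these graphs subconverges to a positive Jacobi function on $\widetilde S$. Thus $\widetilde S$ is stable, and it is flat by [2, 3], a contradiction. So $X$ is injective. Finally, a complete embedded minimal surface with bounded curvature is proper [19, 12]. □

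**Corollary 2.4.** *Let $M_n\in\mathcal M$ and $x_n\in M_n$. Suppose that $w(x_n)\le C$, that $h(x_n)\ge1/C$, and that $h\le C$ on $B_{R_n}(x_n)$, where $R_n\to\infty$. Then a subsequence of $M_n-x_n$ converges as in Theorem 2.3 to some $S\in\mathcal M$, and the functions $F_n$ converge to the function $F$ of $S$.*

*Proof.* The curvatures are bounded, and the $F_n$ subconverge to a holomorphic function which is nonzero at the base point. Near $x_n$, the lifts $\widetilde G_n$ take values in a compact subset of $V$. Their derivatives are bounded above and below by (1.2). So the limit Gauss map is nonconstant. By Hurwitz's theorem it has the required ramification. □

The next theorem reduces our problem to proving that $F$ is constant.

**Theorem 2.5.** *Let $S\in\mathcal M$ have constant $F$. Then $S$ is properly embedded, and there is a nontrivial discrete group $\Gamma$ of translations, preserving $S$ and $N$, with the following properties.*

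(1) *$\widetilde G$ identifies $S/\Gamma$ with $V$. In particular $\mathcal C/\Gamma$ is compact.*

(2) *$\Gamma$ has rank three if and only if $V$ is compact.*

(3) *$\xi$ maps each wing bijectively onto the right half-plane. On the wing,*
$$X=\frac1{2\pi}\big(T\arg\zeta+T^*\log|\zeta|\big)+\mathrm{const}+O(|\zeta|),$$
*where $0\ne T\in\Gamma$, $T^*\perp T$ and $|T^*|=|T|$. Up to a universal sign, the limiting normal is a positive multiple of $T\times T^*$.*

We call $T$ the *period* of the wing.

*Proof.* The curvature is bounded, so $S$ is proper. Take $\varphi$ constant in (1.2). Then $\widetilde G$ is a local homothety between complete surfaces, and so it is a covering.

Let $\Gamma$ be the group of real parts of the periods of $\Phi_0/\varphi$ on $V$. The lift of a loop with real period $T$ runs from a point $p\in S$ to $p+T$. Since $S$ is embedded, the fibers of $\widetilde G$ are exactly the orbits of $\Gamma$. The group is discrete because $S$ is proper and $\widetilde G$ is locally injective. This proves (1).

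If $\Gamma$ has rank three, then $V$ is compact by properness. If $V$ is compact and the rank is smaller, then some linear function descends to a harmonic function on $V$, and $S$ is flat. This proves (2).

The period $T+iT^*$ of $\Phi_0/\varphi$ around a puncture is a nonzero null vector orthogonal to the limiting normal. Integrating near the puncture gives (3). □

To produce limits with constant $F$, we need to know that the supremum of $h$ can be approached within the core.

**Lemma 2.6.** *If $M\in\mathcal M$ and $h$ is bounded, then $\sup_Mh=\sup_{\mathcal C}h$.*

*Proof.* Suppose not. For small $\delta>0$, the supremum of
$$v=\log h-\delta\log(1+w)$$
exceeds $\log\sup_{\mathcal C}h$. Along a maximizing sequence, $w$ is bounded above and $h$ is bounded below. By Corollary 2.4 we obtain a limit surface on which $v$ attains its maximum.

Every core point of the limit is a limit of core points, because the limit Gauss map is open. So the maximum lies in a wing. There $\log h$ and $w$ are harmonic, and $\Delta v=\delta|\nabla w|^2/(1+w)^2>0$ by (1.3). This is a contradiction. □

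## 3. Liouville Properties

Throughout this section $S\in\mathcal M$ has constant $F$. We show that its Weierstrass form cannot be multiplied by a slowly varying function without creating real periods. We write $f\circ T$ for the function $p\mapsto f(p+T)$.

The first lemma is proved by the argument of Choquet and Deny [1]. Related results for harmonic functions on periodic minimal surfaces appear in [9].

**Lemma 3.7.** *A holomorphic function $f$ on $S$ with $|f|\le C(1+w)$ is constant.*

*Proof.* The wings are half-planes. By the Phragmén–Lindelöf principle, any such function satisfies $\sup_S|f|=\sup_{\mathcal C}|f|<\infty$.

Fix $T\in\Gamma$ and let $\mu=\sup_S|f\circ T-f|$. This supremum is also approached in the core, which is compact modulo $\Gamma$. Hence suitable translates of $f$ converge to a bounded holomorphic function $f_\infty$ for which $|f_\infty\circ T-f_\infty|$ attains its maximum $\mu$. Then $f_\infty\circ T-f_\infty$ is constant, and boundedness forces $\mu=0$. So $f$ descends to a bounded holomorphic function on $V$. □

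**Lemma 3.8.** *Some closed curve in $S$ has nonzero flux.*

*Proof.* Otherwise $X^*$ is single valued on $S$. There is then a linear map $Q$ of $\mathbb R^3$ such that $X^*\circ T-X^*=QT$ for all $T\in\Gamma$.

If $V$ is compact, then $X^*-QX$ is harmonic on $V$, and hence constant. So $Qv=\pm N\times v$, with a fixed sign, for every tangent vector $v$. This is impossible because $N$ is onto the sphere.

If $V$ is not compact, then $T^*=QT$ on each wing. By Theorem 2.5(3), wings with parallel periods have the same limiting normal and point in one of two opposite directions. We claim that two such wings point in the same direction.

In rank one, all periods are parallel. There are more than two wings, since otherwise the monotonicity formula would make $S$ a plane. The claim follows.

In rank two, take $\Gamma$ horizontal. No wing is horizontal, since $S/\Gamma$ is proper, so we may assume that infinitely many wings go upward. They meet a high horizontal plane in disjoint curves, each at bounded distance from a line parallel to its period. Their periods are therefore parallel, and the claim follows again.

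Far out, the wings in that direction are ordered graphs. Since $S$ separates $\mathbb R^3$, two consecutive ones have opposite limiting normals. This is a contradiction. □

In the next proof we use the correspondence between support functions and Jacobi functions, as in [15].

**Theorem 3.9.** *Let $f$ be a holomorphic function on $S$ with bounded gradient. If $\operatorname{Re}\int_\gamma f\Phi=0$ for every closed curve $\gamma\subset S$, then $f$ is constant.*

*Proof.* For $T\in\Gamma$ we have $\operatorname{dist}(p,p+T)\le C_T(1+w(p))$. By Lemma 3.7, $f\circ T-f$ is a constant $c_T$. It suffices to show that every $c_T$ vanishes. Indeed, $f$ then descends to $V$ with at most logarithmic growth at the punctures, and so is constant.

Apply the hypothesis to $\gamma$ and $\gamma+T$, where $\gamma$ has nonzero flux. Subtracting shows that $c_T$ is real. Let $Y\colon S\to\mathbb R^3$ be a primitive of $\operatorname{Re}(f\Phi)$. Then
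$$Y\circ T-Y=c_TX+v_T \tag{3.4}$$
for a constant vector $v_T$. Computing $Y(p+T+T')$ in two ways gives $c_TT'=c_{T'}T$. This finishes the proof if $\Gamma$ has rank at least two.

Suppose now that $\Gamma$ is generated by $T=\tau e_3$, with $\tau>0$, and that $c_T\ne0$. After translating $S$ we may assume $v_T=0$. Put
$$u=\langle Y,N\rangle,\qquad s=\langle X,N\rangle .$$
The map $Y$ is harmonic, and $dY=\operatorname{Re}f\,dX-\operatorname{Im}f\,dX^*$ satisfies $\langle dY,dN\rangle=0$. Hence $\Delta u+|A|^2u=0$. The function $N_3$ solves the same equation, so the field
$$J(u)=N_3\nabla u-u\nabla N_3$$
is divergence free.

The limiting normals of the wings are horizontal. Thus $N_3$ and $\nabla N_3$ decay exponentially in $w$, while $u$ and $\nabla u$ grow at most polynomially. The flux of $J(u)$ across $\{x_3=t\}$ is therefore independent of $t$. By (3.4), $u\circ T-u=c_Ts$, so the flux of $J(s)$ across these level sets is zero. The coarea formula gives
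$$\int_{S\cap\{0\le x_3\le\tau\}}\langle J(s),\nabla x_3\rangle=0. \tag{3.5}$$

Let $X^\top$ be the tangential part of $X$. We have $\operatorname{div}X^\top=2$, and the symmetry of $A$ gives $\langle\nabla s,\nabla x_3\rangle=\langle\nabla N_3,X^\top\rangle$. Consequently
$$\langle J(s),\nabla x_3\rangle=\operatorname{div}\big(N_3^2X^\top-sN_3\nabla x_3\big)-2N_3^2 .$$
The field in parentheses is invariant under $T$ and decays exponentially in the wings. So (3.5) says that $\int_{S/\Gamma}N_3^2=0$, which is impossible for a nonflat minimal surface. □

## 4. Decay Estimates

In this section we transfer Theorem 3.9 to surfaces on which $F$ is nearly constant. We say that $F$ is *$\varepsilon$-constant* on a set if $|F-\lambda|\le\varepsilon$ there, for some constant $\lambda$ with $|\lambda|=1$. In that case $1-\varepsilon\le h\le1+\varepsilon$ on the set.

The first lemma is where multiplicity one is used to compare periods.

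**Lemma 4.10.** *Given $\theta>0$ there exist $L>1$ and $\varepsilon_0\in(0,\frac1{10})$ with the following property. If $M\in\mathcal M$, $y\in\mathcal C$, and $F$ is $\varepsilon_0$-constant on $B_L(y)$, then*
$$|\nabla F|(y)\le\theta\sup_{B_L(y)}|\nabla F| .$$

*Proof.* Suppose not. Then there are surfaces $M_n$ and core points $y_n$ such that $F_n$ is $\frac1n$-constant on $B_n(y_n)$ and
$$|\nabla F_n|(y_n)>\theta q_n,\qquad q_n=\sup_{B_n(y_n)}|\nabla F_n| .$$
By Corollary 2.4 we may assume that $(M_n,y_n)$ converges, after translations, to a pointed surface $(S,y)$ with constant $F$. Choose $m$-th roots $\varphi_n$ of $F_n$ converging to a constant $\varphi$. The corresponding lifts $\widetilde G_n$ converge to $\widetilde G$.

Every compact domain of $S$ is a limit of normal graphs in $M_n$, and $\widetilde G$ is a local biholomorphism. By the inverse function theorem, we can correct the graph maps to holomorphic maps $\psi_n$ into $M_n$ with $\widetilde G_n\circ\psi_n=\widetilde G$. By (1.2),
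$$\psi_n^*\Phi_n=\sigma_n\Phi,\qquad \sigma_n=\frac{\varphi}{\varphi_n\circ\psi_n}.$$
The functions $f_n=(\sigma_n-\sigma_n(y))/q_n$ subconverge to a holomorphic function $f$ on $S$ with bounded gradient and $df(y)\ne0$.

If $\gamma\subset S$ is closed, then so is $\psi_n(\gamma)$. Hence $\operatorname{Re}\int_\gamma\sigma_n\Phi=0$, that is,
$$\operatorname{Re}\int_\gamma f_n\Phi=\frac{\operatorname{Im}\sigma_n(y)}{q_n}\,\mathrm{Flux}(\gamma).$$
Taking $\gamma$ from Lemma 3.8, we see that $\operatorname{Im}\sigma_n(y)/q_n$ converges to a real number $c$. Then $f+ic$ contradicts Theorem 3.9. □

An improvement on the core spreads to the wings.

**Lemma 4.11.** *There exists $c_0\in(0,\frac1{100})$ with the following property. Let $M\in\mathcal M$, $y\in\mathcal C$ and $0<\theta\le1$. Suppose that $F$ is $\frac1{10}$-constant on $B_t(y)$, that $|\nabla F|\le q$ on $B_t(y)$, and that $|\nabla F|\le\theta q$ on $\mathcal C\cap B_t(y)$. Then $|\nabla F|\le3\theta^{3/4}q$ on $B_{c_0t}(y)$.*

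*Proof.* In the wings inside $B_t(y)$, (1.3) gives $0.45\,ds\le|d\xi|\le1.1\,ds$. Let $p\in B_{c_0t}(y)$ lie in a wing. Then $w(p)\le1.1\,c_0t$.

Let $D$ be the closed half-disk in $\{\operatorname{Re}\xi\ge0\}$ with radius $t/10$ and center $i\operatorname{Im}\xi(p)$. Segments in $D$ starting at $\xi(p)$ lift to paths of length less than $t/2$. So the inverse branch of $\xi$ through $p$ is defined on $D$, takes values in $B_t(y)$, and maps the diameter into the core.

If $c_0$ is small, the diameter has harmonic measure at least $3/4$ at $\xi(p)$. The two constants theorem, applied to $dF/d\xi$, gives the estimate. □

Iterating the last two lemmas gives an integrable rate of decay. From now on, $\varepsilon_0$ denotes the constant in the next statement.

**Proposition 4.12.** *There exist $\varepsilon_0\in(0,\frac1{10})$ and $C$ with the following property. Let $M\in\mathcal M$, $y\in\mathcal C$, $t\ge1$ and $\varepsilon\le\varepsilon_0$. If $F$ is $\varepsilon$-constant on $B_t(y)$, then*
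$$|\nabla F|\le C\varepsilon t^{-3/2}\quad\text{on }B_{c_0t/2}(y).$$

*Proof.* Choose $\theta$ with $3\theta^{3/4}\le(c_0/2)^2$, and take $L$ and $\varepsilon_0$ from Lemma 4.10. For the moment allow $t\ge1/2$, and put $q(r)=\sup_{B_r(y)}|\nabla F|$. The curvature is bounded on $B_t(y)$, so the interior gradient estimate gives $q(t/2)\le C\varepsilon$.

If $2L\le r\le t/2$, then $|\nabla F|\le\theta q(r)$ on $\mathcal C\cap B_{r/2}(y)$. By Lemma 4.11,
$$q(c_0r/2)\le(c_0/2)^2q(r).$$
Iterating until the radius is less than $2L$, we get $|\nabla F|(y)\le C\varepsilon t^{-2}$.

Apply this, with radius $t/2$, at every point of $\mathcal C\cap B_{t/2}(y)$. Then use Lemma 4.11 on $B_{t/2}(y)$ with $q=C\varepsilon$ and $\theta=t^{-2}$. □

The next proposition turns an upper bound for $|F|$ into near constancy on almost the whole ball. It will be used twice, first under hypothesis (a) and then under (b).

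**Proposition 4.13.** *Fix $\eta\in(0,1)$ and $\Lambda\ge1$. Let $M_n\in\mathcal M$, let $x_n$ be core points with $h(x_n)=1$, and let $R_n\to\infty$. Suppose that $0<\varepsilon_n\le\min(\varepsilon_0,\eta/4)$ and*
$$|F_n|\le1+\Lambda\varepsilon_n\quad\text{on }B_{R_n}(x_n).$$
*Assume one of the following:*

(a) *$\varepsilon_n\to0$;*

(b) *every surface in $\mathcal M$ with bounded $F$ has constant $F$.*

*Then, for large $n$, $|F_n-F_n(x_n)|<\varepsilon_n$ on $B_{(1-\eta)R_n}(x_n)$.*

*Proof.* Put
$$f_n=\frac1{\varepsilon_n}\Big(\frac{F_n}{F_n(x_n)}-1\Big).$$
Then $f_n(x_n)=0$ and $|e^{f_n}|\le e^\Lambda$ on $B_{R_n}(x_n)$. We pass to subsequences freely, and begin with an observation.

(∗) *If $y_n\in B_{(1-\eta/2)R_n}(x_n)$ are core points with $|f_n(y_n)|\le1$, then $f_n-f_n(y_n)\to0$ uniformly on balls of any fixed radius about $y_n$.*

Indeed, Corollary 2.4 gives a limit $S$ based at $y_n$, with bounded $F$. This function is constant: by the maximum principle in case (a), and by assumption in case (b). The functions $e^{f_n}$ converge to a bounded holomorphic function on $S$ which is nonzero at the base point. It is constant by Lemma 3.7, and (∗) follows.

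Suppose the proposition fails. Let $p_n$ be a point of $\{|f_n|\geq1\}$ nearest to $x_n$ in the metric $h\,ds$, and let $D_n$ be its distance from $x_n$ in that metric. Let $U_n$ be the corresponding closed ball of radius $D_n$ about $x_n$. On $U_n$ the function $F_n$ is $\varepsilon_n$-constant, and $|f_n(p_n)|=1$. Since $\varepsilon_n\le\eta/4$, we have $U_n\subset B_{(1-\eta/2)R_n}(x_n)$. By (∗), $D_n\to\infty$.

Let $c\colon[0,D_n]\to U_n$ be a unit speed minimizing geodesic of $h\,ds$ from $p_n$ to $x_n$. Then $B_{t/1.1}(c(t))\subset U_n$. Set $c_1=c_0/100$, and let $t_n\geq0$ be the least number such that
$$w(c(t))\le c_1t\quad\text{for all }t\in[t_n,D_n].$$
Then $w(c(t_n))=c_1t_n$.

For $t\ge\max(t_n,2)$ there is a core point within distance $3c_1t$ of $c(t)$, obtained by following $-\nabla w$. Proposition 4.12, applied at that point with radius $t/2$, gives $|\nabla f_n|\le Ct^{-3/2}$ on $B_{c_1t}(c(t))$. Integrating along $c$ from $x_n$, we obtain
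$$|f_n|\le Ct^{-1/2}\quad\text{on }B_{c_1t}(c(t)),\qquad \max(t_n,2)\le t\le D_n. \tag{4.6}$$

Suppose first that $t_n$ is bounded. Fix $t$ so large that (4.6) applies and gives $|f_n(c(t))|<1/2$. Applying (∗) at a core point near $c(t)$, we get $f_n(p_n)-f_n(c(t))\to0$. This contradicts $|f_n(p_n)|=1$.

Suppose instead that $t_n\to\infty$. We claim that $w\ge c_1t_n/2$ on $c([0,t_n])$. If not, there is a time in this interval at which $w\ge c_1t_n/2$ and $dw/dt\ge c_1/2$.

By (1.3), the curve $\xi\circ c$ has Euclidean curvature $O(e^{-\beta w})$ and speed $1+O(e^{-\beta w})$. As long as $dw/dt\ge c_1/4$ afterwards, its total turning is therefore $O(e^{-\beta c_1t_n/2})$. For large $n$, this inequality on $dw/dt$ must then persist up to $t=D_n$. That is impossible, since $w(x_n)=0$, and the claim is proved.

On $B_{R_n}(x_n)$ we have $|\nabla w|\le C$, and also $t_n\le2R_n$. So there is a fixed $\delta>0$ such that each point of $c([0,t_n])$ is the center of a flat disk of radius $\delta t_n$ inside $B_{R_n}(x_n)$. A bounded number of these disks, with definite overlaps, joins $c(t_n)$ to $p_n$.

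Rescale the disks to unit size. The holomorphic functions $e^{f_n}$ are uniformly bounded on them, and by (4.6) they converge to $1$ on an open subset of the first disk. By Vitali's theorem, $e^{f_n(p_n)}\to1$. This again contradicts $|f_n(p_n)|=1$. □

## 5. Rigidity Theorem

We can now prove the general form of Theorem 0.1.

**Theorem 5.14.** *Let $M\subset\mathbb R^3$ be a complete, connected, oriented, embedded, nonflat minimal surface. Suppose that its Gauss map is ramified over distinct points $a_j\in\mathbb C$ with orders at least $m_j\in\{2,3,\dots,\infty\}$, where $\sum(1-1/m_j)=4$. Then*
$$\omega=c\,\frac{dG}{\prod_j(G-a_j)^{1-1/m_j}}$$
*for a constant $c\neq0$. The surface is properly embedded and periodic, and its quotient by a group of translations is conformally $V$. It is triply periodic if and only if every $m_j$ is finite.*

*Proof.* By Theorem 2.5 it is enough to show that $F$ is constant.

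*Step 1. If $F$ is bounded, then it is constant.* Scale so that $\sup h=1$. By Lemma 2.6 there are core points $x_n$ with $h(x_n)\to1$. Dilate $M$ by $h(x_n)$ and apply Proposition 4.13(a), with
$$\Lambda=1,\qquad \eta=\tfrac12,\qquad \varepsilon_n=h(x_n)^{-m}-1+\tfrac1n .$$
The radii $R_n$ can be as large as we like, so we may arrange that the balls $B_{R_n/2}(x_n)$ contain any two given points. The values of $F$ at these points must then agree.

*Step 2. $F$ is bounded.* By Step 1, hypothesis (b) of Proposition 4.13 holds. Apply the proposition with $\eta=1/200$, with $\varepsilon_n=\varepsilon=\min(\varepsilon_0,\eta/4)$, and with $\Lambda=200^m/\varepsilon$. After scaling, we obtain a constant $L$ with the following property.

(∗∗) *If $x\in\mathcal C$, $Rh(x)\ge L$ and $h\le200h(x)$ on $B_R(x)$, then $\frac12h(x)\le h\le2h(x)$ on $\overline B_{199R/200}(x)$.*

Suppose that $h$ is unbounded. For $x\in\mathcal C$ with $h(x)>0$, let $R(x)<\infty$ be the largest radius such that $h\le200h(x)$ on $B_{R(x)}(x)$. Call $x$ a *peak* if $R(x)h(x)\ge L$.

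We first show that every $z\in\mathcal C$ with $h(z)>0$ has a peak $x'$ nearby, with
$$h(x')\ge h(z),\qquad \operatorname{dist}(z,x')\le 6L/h(z). \tag{5.7}$$
If $h\le2h(z)$ on $\mathcal C\cap\overline B_{3L/h(z)}(z)$, then Lemma 1.2 gives $h\le8h(z)$ on $B_{L/h(z)}(z)$, so $z$ is itself a peak. Otherwise we move to a core point of that ball where $h>2h(z)$, and repeat. The lengths of the steps have sum at most $6L/h(z)$, so the process stops by completeness. This proves (5.7). In particular peaks exist, by Lemma 1.2.

Now let $x$ be a peak. Scale so that $h(x)=1$, and write $R=R(x)\ge L$. There is a point $y$ at distance $R$ from $x$ with $h(y)=200$. Integrate $|\nabla w|\le h$ along a minimizing geodesic from $x$ to $y$. By (∗∗),
$$w(y)\le2R+200\cdot\frac R{200}=3R .$$
Lemma 1.2 provides a core point $z$ with $h(z)\ge50$ and $\operatorname{dist}(y,z)\le12R/200$. By (5.7) there is a peak $x'$ with $h(x')\ge50$ and $\operatorname{dist}(z,x')\le24R/200$.

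Thus $x'$ lies within $37R/200$ of the ball $\overline B_{199R/200}(x)$, on which $h\le2$. On the other hand, (∗∗) at $x'$ gives $h\ge25$ on $\overline B_{199R(x')/200}(x')$. The two balls are disjoint, and so
$$R(x')\le\tfrac12R(x),\qquad \operatorname{dist}(x,x')\le2R(x),\qquad h(x')\ge50\,h(x).$$
Repeating this construction gives a Cauchy sequence in $M$ along which $h\to\infty$. This contradicts completeness. □

*Proof of Theorem 0.1.* Apply Theorem 5.14 with $q=4$ and every $m_j=\infty$. Then $m=1$, and $V$ is a sphere with four punctures. By Theorem 2.5, $\Gamma$ has rank one or two, and $M/\Gamma$ is properly embedded with genus zero. It has four ends, each asymptotic to a flat half-cylinder; that is, its ends are of Scherk type.

In rank two, Lazard-Holly and Meeks [6] proved that a properly embedded genus zero quotient comes from a doubly periodic Scherk surface. In rank one, a properly embedded genus zero quotient with four Scherk type ends comes from a singly periodic Scherk surface, by Meeks and Rosenberg [10]; see also [17]. □

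At the opposite extreme we may take $q=8$ and every $m_j=2$. Then $V$ is a compact hyperelliptic surface of genus three.

**Corollary 5.15.** *If the Gauss map of a complete, connected, oriented, embedded, nonflat minimal surface in $\mathbb R^3$ is ramified with order at least two over eight points, then the surface is triply periodic, with a quotient of genus three.*

Fujimoto's curvature estimate [4] requires five omitted points. For embedded surfaces four are enough, unless they are in the position that occurs for Scherk's surfaces.

**Corollary 5.16.** *Given four distinct points of the sphere which do not form two antipodal pairs, there exists $C$ such that every compact, oriented, embedded minimal surface $\Sigma\subset\mathbb R^3$ whose Gauss map omits these points satisfies*
$$|A|(x)\,\operatorname{dist}(x,\partial\Sigma)\le C\quad\text{for all }x\in\Sigma .$$

*Proof.* If not, take surfaces on which the maximum of the left side tends to infinity. Translate a maximum point to the origin, and rescale so that $|A|=1$ there. Then $|A|\le2$ on balls whose radii tend to infinity.

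By Theorem 2.3 and Hurwitz's theorem, a limit is complete, embedded and nonflat, and its Gauss map omits the four points. By Theorem 0.1 it is a Scherk surface. The values omitted by a Scherk surface form two antipodal pairs, a contradiction. □

## 6. An example showing the role of embeddedness

We end by checking that Theorem 5.14 fails for immersed surfaces, even if the curvature is bounded and $F$ is nearly constant.

Let $G$ be the universal covering map from the unit disk, with coordinate $z$, onto $\overline{\mathbb C}\setminus\{a_1,\dots,a_4\}$. For $0<\delta<1$ put
$$\omega=(1+\delta z)\,\frac{dG}{\prod_j(G-a_j)} .$$
The disk is simply connected, so these data define a minimal immersion. Its metric is $|1+\delta z|^2$ times that of the Voss surface obtained for $\delta=0$. Hence it is complete and has bounded curvature, and its Gauss map omits the four points. However,
$$F=\frac1{1+\delta z}$$
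is not constant, although it is uniformly close to $1$ for small $\delta$.

These surfaces have no period conditions to satisfy. For an embedded surface, multiplicity one supplies the closed curves $\psi_n(\gamma)$ in the proof of Lemma 4.10, and their periods exclude such a perturbation.
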